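# On a nucleation scheme for ideal magnetohydrodynamics reaching the Onsager exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We transfer the plate-by-plate nucleation algorithm for martensite of Della Porta, Rüland, Taylor and Zillinger to ideal incompressible magnetohydrodynamics. In two dimensions we construct bounded weak solutions with nowhere vanishing magnetic field which conserve neither energy nor cross helicity, and which belong to $W^{s,p}$ of space-time whenever $sp<1$. For $p=3$ this is the flexible half of the $L^3$-based Onsager conjecture for these equations. We obtain the same result in three dimensions with non-zero magnetic helicity. We also show that an Alfvén discontinuity has infinitely many continuations of this regularity which lose energy.

## 1. Introduction

A perfectly conducting, inviscid, incompressible fluid with velocity $u$, magnetic field $B$ and total pressure $\pi$ obeys the equations of ideal magnetohydrodynamics (MHD),

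$$
\begin{aligned}
&\partial_tu+\operatorname{div}(u\otimes u-B\otimes B)+\nabla\pi=0,\\
&\partial_tB+\operatorname{div}(B\otimes u-u\otimes B)=0,\qquad \operatorname{div}u=\operatorname{div}B=0 .
\end{aligned}\tag{1}
$$

Smooth periodic solutions conserve the *energy* and the *cross helicity*,

$$
\mathcal E(t)=\frac12\int |u|^2+|B|^2\,dx,\qquad \mathcal H(t)=\int u\cdot B\,dx .
$$

The same is true of weak solutions with $u,B\in L^3_tB^{\alpha}_{3,\infty}$ for some $\alpha>1/3$, see [CKS, KL]. In analogy with Onsager's conjecture for the Euler equations, one expects both conservation laws to fail below $1/3$, see [BV].

The magnetic invariants are much more robust. They are the magnetic helicity in three dimensions and the integrals of functions of the flux function in two dimensions. The problem is therefore to break the conservation of $\mathcal E$ and $\mathcal H$ within a non-trivial magnetic topology which is preserved. The planar case is particularly constrained: there the field lines of a bounded field are the level sets of a Lipschitz function which is transported by $u$.

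### 1.1. The model and the main results

Solutions of (1) are understood in the sense of distributions. We call a solution on a bounded space-time domain *almost BV* if

$$
u,B,\pi\in L^\infty\cap W^{s,p}\quad\text{for all } s\in(0,1),\ p\in[1,\infty)\text{ with } sp<1 ,
$$

where the Sobolev spaces are taken in space-time. Such a solution lies in $L^3_tB^\alpha_{3,\infty}$ for every $\alpha<1/3$.

**Theorem 1.** *For every $\eta>0$ there is a solution of (1) on $\mathbb R\times\mathbb R^2$ with the following properties.*

1. *It equals $(u,B,\pi)=(0,e_1,0)$ outside $(0,1)^3$, and $|u|+|B-e_1|\le\eta$ almost everywhere.*
2. *It is almost BV on bounded domains.*
3. *Regarded as a solution on $\mathbb R\times\mathbb T^2$, it conserves neither $\mathcal E$ nor $\mathcal H$.*

The second result concerns the Cauchy problem. For $\alpha>0$ let $j$ be the $1$-periodic function equal to $\alpha$ on $(0,\frac12)$ and to $-\alpha$ on $(\frac12,1)$. The pair of Alfvén discontinuities

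$$
u=(0,-j(x_1-t)),\qquad B=(1,j(x_1-t)),\qquad \pi=0\tag{2}
$$

solves (1) and has $\mathcal E=\frac12+\alpha^2$ and $\mathcal H=-\alpha^2$.

**Theorem 2.** *Let $\alpha,\eta>0$. For every sufficiently small $\sigma>0$ there is an almost BV solution on $(0,1)\times\mathbb T^2$ which has the same initial datum as (2), satisfies $B_1\ge\frac12$, and obeys*

$$
|\mathcal E(t)-\mathcal E(0)+\sigma t|+|\mathcal H(t)-\mathcal H(0)-\sigma t|\le\eta\,\sigma t\qquad\text{for a.e. }t\in(0,1).
$$

In particular, the inequality $\mathcal E(t)\le\mathcal E(0)$ does not select (2).

**Theorem 3.** *There is an almost BV solution on $(-1,1)\times\mathbb T^3$ which conserves neither $\mathcal E$ nor $\mathcal H$. Its magnetic field has mean zero and satisfies $|B|\ge\frac12$, and its magnetic helicity is a non-zero constant.*

**Remark 1.1.** For $p\le3$, a bounded function in $W^{s,p}$ belongs to $W^{sp/3,3}$. By [KL], the threshold $sp=1$ is therefore optimal for every $p\in(1,3]$. We make no claim at $sp=1$. Our solutions are discontinuous, so the Hölder version of the conjecture is not addressed. We also do not prove that $\mathcal E$ is monotone, or that a local energy inequality holds.

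### 1.2. Context

Following the work of De Lellis and Székelyhidi [DS] on the Euler equations, bounded non-conservative solutions of three-dimensional MHD were constructed in [BLL] and [FLS1]. Solutions with prescribed magnetic helicity appear in [FLS2], and solutions which do not conserve it in [BBV]. In the plane, [FLS1] proves an obstruction: no finite energy solution with non-trivial magnetic field is compactly supported in space-time. Theorem 1 shows that compactly supported perturbations of a uniform field do exist.

The closest results with positive regularity are the following.

- In three dimensions, Miao, Nie and Ye [MNY] reach every Hölder exponent below $1/3$ by a symmetry reduction to Euler flows.
- With non-zero magnetic helicity, Enciso, Peñafiel-Tomás and Peralta-Salas [EPP] obtain a small Hölder exponent. Giardi and Székelyhidi [GS] obtain every exponent below $1/5$.
- In two dimensions, [MNY] obtains every exponent below $1/5$ by keeping the magnetic field spatially separated from the oscillations of the velocity.

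To our knowledge, the exponent $1/3$ had not been reached, on any integrability scale, in two dimensions or with non-zero magnetic helicity. Nor do we know of a planar construction in which the magnetic field vanishes nowhere. For the Euler equations, the $L^3$-based theory is developed in [NV, GKN], and bounded $BV$ solutions conserve energy [DI].

### 1.3. Nucleation, thin layers and regularity

Our scheme is modelled on the algorithm for martensitic avalanches in [DRTZ]. There, exactly compatible plates are inserted into the untransformed part of a sample and are never changed afterwards. Fractional regularity follows by summing $\operatorname{Per}^{sp}\,\mathrm{Vol}^{1-sp}$ over the plates, as in [RZZ, DR]. We keep both ideas, in space-time and with deterministic choices.

The additional point is that our plates come in stacks which leave only a thin layer untransformed. A stack of $L$ plates in the unit cube leaves about $L^2$ cells of size $1/L$. They contribute $L^{sp-1}$ to the sum, and this is small precisely when $sp<1$.

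Several tools are borrowed. Refinement towards an interface goes back to [KM], and piecewise affine building blocks under a nonlinear constraint to [MS, C]. We keep the induction equation exact at every stage, as is also done in [EPP, GS], and use classical flux coordinates for this purpose.

### 1.4. Outline of the remainder of the article

Section 2 fixes notation and Section 3 introduces subsolutions and replacements. Section 4 constructs two kinds of plates. Section 5 uses them to reduce the error in the momentum equation. Section 6 contains the algorithm and its analysis, and Section 7 proves the theorems. A covering result is deferred to the appendix.

## 2. Notation

- Points of space-time are $X=(t,x)\in\mathbb R^3$. The operators $\operatorname{div}$ and $\nabla^\perp=(\partial_2,-\partial_1)$ act on $x$. We write $\mathsf J=e_1\otimes e_2+e_2\otimes e_1$ and $Q_0=(0,1)^3$.
- *Piecewise constant* and *piecewise affine* refer to finitely many polytopes.
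- A *tiling* of a set is a countable family of disjoint open cubes in it which covers it up to a null set.
- The *weight* of a family $\mathcal Q$ of cubes with side lengths $\ell(Q)$ is $W_\theta(\mathcal Q)=\sum_{Q\in\mathcal Q}\ell(Q)^{3-\theta}$.
- The exponent $\theta\in(0,1)$ is arbitrary and will play the role of $sp$. No construction depends on it. Constants $C_\theta$ may depend on $\theta$, and constants $C$ do not.
- $\mathcal R=\{r\in\mathbb R:1\le|r|\le1.1\}$.

## 3. Subsolutions and replacements

### 3.1. States and their defect

**Definition 3.1.** A *state* is a triple $z=(u,B,S)\in\mathbb R^2\times\mathbb R^2\times\mathbb R^{2\times2}_{sym}$. A *subsolution* is a bounded field of states which satisfies the second line of (1) and $\partial_tu+\operatorname{div}S=0$.

Set $R=S-u\otimes u+B\otimes B$. If $B\ne0$, put $B^\perp=(-B_2,B_1)$ and

$$
T=\frac{B\cdot RB-B^\perp\cdot RB^\perp}{|B|^4},\qquad N=\frac{B\cdot RB^\perp}{|B|^4},\qquad D(z)=\max\{|T|^{1/2},(20|N|)^{1/3}\}.
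$$

We call $D(z)$ the *defect*, and we call $z$ *exact* if $D(z)=0$. A subsolution with exact values solves (1) with $\pi=\frac12\operatorname{tr}R$.

The class of subsolutions is invariant under adding constants to $S$ and under the maps

$$
(u+v,\,B,\,S+u\otimes v+v\otimes u+v\otimes v)(t,x-vt),\qquad (Mu,\,MB,\,MSM^T)(t,M^{-1}x),\tag{3}
$$

where $v\in\mathbb R^2$ and $M\in GL(2)$. The numbers $T$ and $N$ are unchanged if $M$ is a multiple of a rotation and the added constant is a multiple of the identity. In this way every state with $B\neq0$ can be *normalised* to

$$
u=0,\qquad B=e_1,\qquad R=T\,e_1\otimes e_1+N\mathsf J .
$$

On $\mathcal K_\Lambda=\{|z|\le\Lambda,\ |B|\ge1/\Lambda\}$ the normalising maps and their inverses are bounded in terms of $\Lambda$.

### 3.2. Potentials

Let $g$ be Lipschitz, let $Y$ be Lipschitz in $x$, and suppose that $\operatorname{div}Y=-2\partial_tg$. Define a symmetric matrix $S[g,Y]$ by

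$$
S_{11}=\partial_2Y_1,\qquad S_{12}=-\partial_tg-\partial_1Y_1=\partial_tg+\partial_2Y_2,\qquad S_{22}=-\partial_1Y_2 .\tag{4}
$$

Then $\partial_t\nabla^\perp g+\operatorname{div}S[g,Y]=0$.

For the induction equation we use *flux coordinates* $(t,\xi,y)$, defined by

$$
x_1=\xi,\qquad x_2=y+h(t,\xi,y).
$$

Here $h$ is continuous and piecewise affine, with $A:=1+h_y\in[\frac12,\frac32]$. Subscripts $t,\xi,y$ denote derivatives in flux coordinates, while $\partial_t,\partial_1,\partial_2$ refer to $(t,x)$. Thus $dx=A\,d\xi\,dy$ and

$$
A\,\partial_tg=Ag_t-h_tg_y,\qquad A\,\partial_1g=Ag_\xi-h_\xi g_y,\qquad A\,\partial_2g=g_y .\tag{5}
$$

Given a Lipschitz function $\phi$, set

$$
B=\nabla^\perp y=e_1-\nabla^\perp h=\frac{(1,h_\xi)}{A},\qquad u=\nabla^\perp\phi .\tag{6}
$$

By (5), $\partial_ty+u\cdot\nabla y=-(h_t+\phi_\xi)/A$. Hence the second line of (1) holds whenever

$$
h_t+\phi_\xi=0.\tag{7}
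$$

In that case $u=\phi_yB+h_te_2$.

**Lemma 3.2.** *Let $g$ be piecewise constant and compactly supported, with zero integral along almost every line parallel to a vector $e$. Assume that every face across which $g$ jumps is transversal to $e$. Then*

$$
I_eg(X)=\int_{-\infty}^0g(X+\tau e)\,d\tau
$$

*is Lipschitz, piecewise affine and supported in the convex hull of $\operatorname{supp}g$, and $\partial_eI_eg=g$. Its gradient is the sum of $[g]\,n/|n\cdot e|$ over the faces crossed by the half-line, where $n$ is the normal and $[g]$ the jump. This gradient jumps only across these faces and across planes spanned by $e$ and one of their edges.*

*If $e$ is a spatial vector, the same holds within a slab $\{t_0<t<t_1\}$, with no condition on the two bounding planes.*

*Proof.* The distributional gradient of $g$ is the sum of the surface measures on the faces with densities $[g]n$. Integrate this identity along $e$. ∎

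We write $I_\xi$ and $I_y$ for the corresponding operators in flux coordinates.

### 3.3. Replacements

**Definition 3.3.** A *replacement* of a state $z$ is a subsolution on $\mathbb R^3$ which equals $z$ outside $Q_0$, together with a tiling of $Q_0$ by cubes on which it is constant.

If $u_1B_2-u_2B_1$ is regarded as a further unknown, the equations for a subsolution are linear. Hence rescaled replacements with uniformly bounded values may be inserted simultaneously into disjoint cubes on which a subsolution is constant. Weights multiply under this operation.

By Lemma A.1, a replacement of the normalisation of $z\in\mathcal K_\Lambda$ gives a replacement of $z$. Weights and distances between states change by factors depending only on $\Lambda$ and $\theta$. We use this without further comment.

**Lemma 3.4.** *Start from a constant state and declare $Q_0$ active. At stage $j\ge1$ insert into every active cube a rescaled replacement. Suppose that its tiling consists of finished cubes of weight at most $\mathsf f_j$ and active cubes of weight at most $\mathsf a_j$. If the values stay bounded and $\prod_{i\le j}\mathsf a_i\to0$, then the fields converge almost everywhere to a replacement. It is tiled by the finished cubes, and*

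$$
W_\theta\le\sum_{j\ge1}\mathsf f_j\prod_{i<j}\mathsf a_i .
$$

*Proof.* After stage $j$ the active cubes have weight, and hence volume, at most $\prod_{i\le j}\mathsf a_i$. So the sequence is eventually constant at almost every point, and the equations pass to the limit by dominated convergence. Summing over the stages gives the bound. ∎

## 4. The building blocks

### 4.1. A profile and a divergence equation

Let $\Omega=(-6,6)\times(0,8)\times(-6,6)$ and

$$
\begin{aligned}
f_0(t,\xi,y)&=\big(\min\{\xi,\ 2-\xi,\ 1.05\,\xi+3-|t|,\ 1.1\,\xi+3-|y|\}\big)_+,\\
f(t,\xi,y)&=f_0(t,\xi,y)-f_0(t,\xi-2,y)-f_0(t,\xi-4,y)+f_0(t,\xi-6,y).
\end{aligned}
$$

The four terms have essentially disjoint supports, and $f$ has the following properties.

- **(f1)** It vanishes outside $\Omega$, is even in $y$, and satisfies $\int f\,d\xi=\int\xi f\,d\xi=0$.
- **(f2)** It is independent of $t$ for $|t|\le3$ and independent of $y$ for $|y|\le3$. If both inequalities hold and $0<\xi<8$, then $|f_\xi|=1$. In general $f_\xi\in\mathcal R\cup\{0\}$.
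- **(f3)** All faces across which $\nabla f$ jumps are transversal to the $\xi$-direction, since the slopes $0,1,-1,1.05,1.1$ are distinct.

For small $\mu>0$ we use the flux coordinates given by $h=\mu f$. They map $\Omega$ onto itself.

**Lemma 4.1.** *Fix a partition of $\Omega\cap\{|y|>1\}$ into finitely many convex polytopes on which $f$ is affine. There are $\mu_0,C>0$ such that the following holds for $\mu\le\mu_0$.*

*Let $a$ be constant on each polytope and zero elsewhere, with $\int a(t,x)\,dx=0$ for almost every $t$. Then $a=\operatorname{div}Y$, where $Y$ vanishes outside $\Omega$, is affine on at most $C$ simplices, and is Lipschitz in $x$ with constant at most $C\|a\|_\infty$. Moreover:*

1. *$Y$ is independent of $x_2$ in the strip $|x_2|<\frac12$.*
2. *$Y$ vanishes in this strip if $\int_{x_2>0}a\,dx=0$ for almost every $t$.*
3. *$Y$ vanishes during every time interval in which $a$ does.*

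*Proof.* Cut the polytopes by the planes $t=\mathrm{const}$ through all their vertices. Since $Y$ may jump in time, we can treat each of the resulting slabs separately. Rescale the slab to $0<t<1$.

Subdivide the pieces into tetrahedra without adding vertices. A tetrahedron $\Delta$ has *type* $m\in\{1,2,3\}$ if $m$ of its vertices lie at time $1$. Its slice at time $t$ has area $|\Delta|q_m(t)$, where $q_m$ is a fixed positive multiple of $t^{m-1}(1-t)^{3-m}$. The three functions $q_m$ are linearly independent. Passing from flux coordinates to $(t,x)$ preserves types and moves vertices by $O(\mu)$.

*Moving one vertex.* Suppose that $\Delta'$ arises from $\Delta$ by moving a vertex $v$ to a point $v'$ at the same time, and put $e=v'-v$. The affine map from $\Delta$ to $\Delta'$ which fixes the other three vertices moves points parallel to $e$. It scales lengths in that direction by $|\Delta'|/|\Delta|$. Hence

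$$
g=\chi_\Delta/|\Delta|-\chi_{\Delta'}/|\Delta'|
$$

has zero integral along lines parallel to $e$. For $v'$ outside finitely many lines, $\Delta'$ is non-degenerate and all faces of $\Delta$ and $\Delta'$ inside the slab are transversal to $e$. Lemma 3.2 then gives $g=\operatorname{div}(e\,I_eg)$.

*Reduction to standard tetrahedra.* For each $m$ choose a generic tetrahedron $\Delta_m^+$ of type $m$ in $\overline\Omega\cap\{x_2>\frac12\}$. Let $\Delta_m^-$ be its translate by $-6.5\,e_2$. At $\mu=0$, each of our finitely many tetrahedra of type $m$ can be carried to $\Delta_m^+$ or to $\Delta_m^-$, according to the sign of $x_2$, by four such moves. The transversality conditions are open, so they hold uniformly for small $\mu$. It follows that

$$
a=\operatorname{div}Y'+\sum_m\frac{c_m^+\chi_{\Delta_m^+}+c_m^-\chi_{\Delta_m^-}}{|\Delta_m^+|},
$$

where $Y'$ is supported in $\{|x_2|\ge\frac12\}$, and $Y'$ and $c_m^\pm$ satisfy the required bounds.

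Integrating gives $\int_{\pm x_2>0}a\,dx=\sum_mc_m^\pm q_m(t)$. Hence $c_m^-=-c_m^+$. By genericity, the faces of $\Delta_m^\pm$ inside the slab are transversal to $e_2$. So the remaining sum is the divergence of $e_2$ times its primitive $I_{e_2}$.

This primitive is independent of $x_2$ in the strip, and it vanishes if all $c_m^+$ do. This proves (1) and (2). Property (3) holds because $a=0$ on a slab gives $Y=0$ there. ∎

### 4.2. Plates crossing the field lines

**Proposition 4.2.** *Let $z$ be a normalised state and $L\in\mathbb N$. Let $0<\varepsilon\le\lambda\le1$, $|c|\le2$ and $|\kappa|\le1$, and let $w\in\mathbb R^2$ satisfy $|w|\le2$ and $|w_2|\ge\varepsilon$. Put*

$$
\zeta=\big(-c\lambda w,\ \ \lambda w,\ \ -c^2\lambda(e_1\otimes w+w\otimes e_1)+\kappa\,w\otimes w\big).
$$

*Then $z$ has a replacement whose tiling splits into a* core *and a* layer *with the following properties.*

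1. *On the core the values are $z\pm\zeta$.*
2. *On each cube of the layer the value is within $\varepsilon$ of $z+r\zeta$ for some $r\in\mathcal R\cup\{0\}$.*
3. *The layer has volume at most $C/L$, and*

$$
W_\theta(\mathrm{core})\le C_\theta\,\varepsilon^{-C}L^\theta,\qquad W_\theta(\mathrm{layer})\le C_\theta\,\varepsilon^{-C}L^{\theta-1}.
$$

For later use we record that the state $z+r\zeta$ has

$$
B=e_1+r\lambda w,\qquad R=R(z)+(1-c^2)(B\otimes B-e_1\otimes e_1)+r\kappa\,w\otimes w .\tag{8}
$$

*Proof.* *Step 1: Kinematics of one plate.* By (f1), (f3) and Lemma 3.2, the functions $F=-I_\xi f_t$ and $G=I_\xi f_y$ are Lipschitz, piecewise affine and vanish outside $\Omega$. The pair $h=\mu f$, $\phi=\mu F$ satisfies (7). Therefore

$$
u^0=\mu\nabla^\perp F,\qquad e_1+b^0,\quad\text{where } b^0=-\mu\nabla^\perp f=\frac{\mu}{A}(-f_y,f_\xi),
$$

solve the second line of (1).

*Step 2: Stresses.* Let $g\in\{f,F\}$. By (f1), $g$ is even in $y$ and $\int g\,d\xi=0$. Since $gf_y$ is odd in $y$,

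$$
\int g\,dx=\iint g\,(1+\mu f_y)\,d\xi\,dy=0\qquad\text{for all }t.
$$

For $|y|\le3$ we have $\partial_tg=g_t(t,\xi)$. Put $Z(t,\xi)=-2\int_0^\xi g_t(t,\xi',0)\,d\xi'$. This function is piecewise affine and Lipschitz in $\xi$, and it vanishes for $\xi\notin(0,8)$. Let $\tilde Z$ be its truncation at the levels $\pm\|Z\|_\infty(2-|y|)_+$.

The function $a=-2\partial_tg-\partial_1\tilde Z$ has zero spatial mean and vanishes for $|y|<1$ and for $|t|<3$. By (5), it is uniformly bounded and constant on the cells of a partition which does not depend on $\mu$. Adding $\tilde Ze_1$ to the field from Lemma 4.1, we obtain $Y^g$ with $\operatorname{div}Y^g=-2\partial_tg$. Set

$$
S^0=\mu S[F,Y^F],\qquad S^1=-\mu S[f,Y^f].
$$

These fields are $O(\mu)$, vanish for $|t|<3$, and satisfy

$$
\partial_tu^0+\operatorname{div}S^0=0,\qquad \partial_tb^0+\operatorname{div}S^1=0.\tag{9}
$$

We also need a divergence-free stress which follows the pattern of $f_\xi$. By (5),

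$$
A\operatorname{div}(G,-f)=\mu(f_y^2-f_\xi G_y).
$$

The right side vanishes for $|y|<3$. By the divergence theorem and (f1), $\operatorname{div}(G,-f)$ has zero integral over each of the half-planes $\{\pm x_2>0\}$.

Lemma 4.1 gives a correction $Y'$, with spatial gradient $O(\mu)$ and vanishing in the strip $|x_2|<\frac12$, such that $Y=(G,-f)+Y'$ is divergence-free. The stress $\Sigma=S[0,Y]$ satisfies

$$
\operatorname{div}\Sigma=0,\qquad|\Sigma|\le C,\qquad\Sigma_{22}=f_\xi+O(\mu),
$$

and $\Sigma=f_\xi\,e_2\otimes e_2$ in the strip.

*Step 3: The stack.* The five fields $u^0,b^0,S^0,S^1,\Sigma$ vanish outside $\Omega$. They are independent of $x_2$ in the strip, so we may widen the strip to height $8L$. For $0<t<1$ the fields $u^0,S^0,S^1$ vanish and $b^0$ is independent of $t$, so we may repeat this time slab $8L$ times. Finally we place $L$ copies side by side in the $x_1$-direction. All the equations above are preserved.

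The fields now live in a box with sides comparable to $L$. In each unit cube they are constant off at most $C$ planes. Call the part of the widened strip lying in the repeated slabs the core. There

$$
u^0=0,\qquad S^0=S^1=0,\qquad b^0=\pm\mu e_2,\qquad \Sigma=\pm e_2\otimes e_2,
$$

with the same sign in $b^0$ and $\Sigma$. The rest of the box is the layer, and it meets at most $CL^2$ unit cubes. After rescaling by $1/L$, Lemma A.1(i) gives weights at most $C_\theta L^\theta$ for the core and $C_\theta L^{\theta-1}$ for the layer.

*Step 4: Direction and speed.* Let $Me_1=e_1$ and $Me_2=(\lambda/\mu)w$. Transform all five fields by $M$ as in (3), and mark the results with a hat. Evaluating them at $(\mu^2t,\,x-cte_1)$, define

$$
\begin{aligned}
B&=e_1+\hat b^0,\qquad u=\mu^2\hat u^0-c\,\hat b^0,\\
S&=S_z+c(e_1\otimes u+u\otimes e_1)+\mu^4\hat S^0-c\mu^2\hat S^1+\kappa(\mu/\lambda)^2\hat\Sigma ,
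\end{aligned}
$$

where $S_z$ is the last component of $z$.

In the frame moving with velocity $ce_1$ the fluid velocity is $\mu^2\hat u^0-cB$. The term $-cB$ does not contribute to $B\otimes u-u\otimes B$, so the induction equation holds. The equation $\partial_tu+\operatorname{div}S=0$ follows from (9) and from $\operatorname{div}(e_1\otimes u+u\otimes e_1)=\partial_1u$.

For $\mu\le\lambda$ we have $|M|\le C/\mu$ and

$$
\hat b^0=\lambda f_\xi w+O(\mu),\qquad(\mu/\lambda)^2\hat\Sigma=f_\xi\,w\otimes w+O(\mu/\lambda).
$$

Hence $(u,B,S)=z+f_\xi\zeta+O(\mu/\lambda)$, and the error vanishes in the core. Choosing $\mu=\varepsilon^2/C$ with $C$ large gives (1) and (2). The linear part of the change of variables and its inverse are bounded by $C\varepsilon^{-C}$. So Lemma A.1(ii) gives (3). ∎

### 4.3. Plates parallel to the field lines

The second building block removes the defect completely, provided that $N=0$.

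**Proposition 4.3.** *Let $z$ be a normalised state with $N=0$ and $|T|$ sufficiently small, and let $L\in\mathbb N$. Then $z$ has a replacement with values within $C|T|^{1/2}$ of $z$. Its tiling splits into a core, on which the values are exact, and a layer, with*

$$
W_\theta(\mathrm{core})\le C_\theta L^\theta,\qquad W_\theta(\mathrm{layer})\le C_\theta L^{\theta-1}.
$$

*Proof.* We may assume that $T\ne0$. We may also assume $L\ge9$, since otherwise we leave $z$ unchanged and call $Q_0$ the layer. Let $c=2$ if $T>0$ and $c=\frac12$ if $T<0$. Define $\beta>0$ by

$$
T=\frac{(c^2-1)\beta^2}{1-\beta^2}.\tag{10}
$$

Then $\beta\le C|T|^{1/2}$.

*Step 1: The profile.* In the variables $(s,\xi,y)$, where $s=ct$, put

$$
\ell_1=-\xi-2y,\qquad\ell_2=2(L+\xi-s)-4y,\qquad\ell_3=3(L+\xi+s)-3y .
$$

The function $\big(\min\{y,2-y,\ell_1,\ell_2,\ell_3\}\big)_+$ is supported in $\{|s|-L\le\xi\le0,\ 0\le y\le2\}$. Let $g$ be its extension which is odd in $\xi$ and odd in $y$.

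The only faces of $g$ parallel to the $\xi$-direction lie in planes $y=\mathrm{const}$, and $g_s$ does not jump across these. By Lemma 3.2, $\Gamma=-I_\xi g_s$ is Lipschitz and piecewise affine. It is even in $\xi$ and odd in $y$. Both $g$ and $\Gamma$ vanish outside the plate

$$
P=\{|s|+|\xi|<L,\ |y|<2\}.
$$

Their gradients and their numbers of faces are bounded independently of $L$.

We claim that all faces of $g$ and $\Gamma$ are transversal to the $y$-direction. For $g$ this holds because the six functions $0,y,2-y,\ell_1,\ell_2,\ell_3$ have distinct $y$-slopes. The additional faces of $\Gamma$ are spanned by the $\xi$-direction and an edge of $g$. Along an edge, three of the six functions coincide, and there are three cases.

- Two of them belong to $\{0,y,2-y\}$. Then the new face lies in a plane $y=\mathrm{const}$.
- Exactly one belongs to $\{0,y,2-y\}$, say with $y$-slope $m\in\{0,\pm1\}$, and the others are $\ell_i,\ell_j$. The Jacobian determinant of $(\ell_i-my,\ell_j-my)$ with respect to $(\xi,y)$ is $8+3m$, $9+4m$ or $6+m$. It is non-zero, so $s$ is not constant along the edge. The new face is therefore transversal to the $y$-direction.
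- The three functions are $\ell_1,\ell_2,\ell_3$. This does not occur, because $6\ell_1+\frac32\ell_2+\ell_3=6L-21y\ge12$, whereas $|g|\le1$.

The directions of all these faces are independent of $L$.

*Step 2: The subsolution.* Set $h=\beta g$ and $\phi=c\beta\Gamma$. Then (7) holds, and we define $u$ and $B$ by (6). Let

$$
Y_1=2(1-T)h,\qquad Y_2=I_yq,\qquad q=-2(1-T)h_\xi-2(A\phi_t-h_t\phi_y).
$$

The function $q$ is odd in $y$. By Step 1 and Lemma 3.2, $Y$ is Lipschitz with constant $C\beta$, has a bounded number of pieces, and vanishes outside $P$. By (5), $\operatorname{div}Y=-2\partial_t\phi$. Hence

$$
S=(T-1)\,e_1\otimes e_1+S[\phi,Y]
$$

completes $(u,B)$ to a subsolution. It equals $z$ outside $P$ and is within $C\beta$ of $z$ everywhere.

*Step 3: Exactness.* Call core the part of $P$ in which $(s,\xi)$ has distance at least a large absolute constant from the axes and from $\{|s|+|\xi|=L\}$. Let $H$ be the odd extension of $(\min\{y,2-y\})_+$. In the core, $g=\pm H(y)$.

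For a core point with $\xi<0$, we have $g_s=-\operatorname{sgn}(s)\,g_\xi$ along the half-line which defines $\Gamma$. Hence $\Gamma=\operatorname{sgn}(s)H(y)$, and by evenness this also holds for $\xi>0$. Consequently, in the core,

$$
A=1\pm\beta,\qquad B=e_1/A,\qquad u=\pm c\beta B,\qquad Y_2=0,\qquad \partial_t\phi=\partial_1Y_1=0 .
$$

By (4), $S$ is a multiple of $e_1\otimes e_1$, with

$$
S_{11}=(T-1)+2(1-T)(1-B_1)=(T-1)(2B_1-1).
$$

Both possible values $B_1=1/(1\pm\beta)$ satisfy $2B_1-1=(1-\beta^2)B_1^2$. By (10),

$$
S_{11}=(c^2\beta^2-1)B_1^2=u_1^2-B_1^2 .
$$

So the values in the core are exact.

Finally, stack $L$ plates in the $x_2$-direction. They fill a parallelepiped with sides comparable to $L$. In each unit cube the field is constant off at most $C$ planes, and the complement of the core meets at most $CL^2$ unit cubes. Lemma A.1 concludes the proof. ∎

## 5. Reduction of the defect

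The layers of the two building blocks may have a larger defect than the original state. In this section we show how to reduce it again while moving the state only slightly. The first step is to eliminate the case $r=0$ from Proposition 4.2.

**Lemma 5.1.** *In the setting of Proposition 4.2, with $\varepsilon$ sufficiently small, $z$ has a replacement whose values are all within $C\varepsilon$ of $\{z+r\zeta:r\in\mathcal R\}$. Its tiling satisfies $W_\theta\le\exp(C_\theta|\log\varepsilon|^2)$.*

*Proof.* We use Lemma 3.4. At stage $j$, normalise the value $z'$ of an active cube. Apply Proposition 4.2 with the given $\lambda,w,c,\kappa$, with $2^{-j}\varepsilon$ in place of $\varepsilon$, and with $L=2^{j^2}$. The layer cubes with $r=0$ remain active and all other cubes are finished.

By induction, all active values are within $2\varepsilon$ of $z$. The normalising maps are thus $C\varepsilon$-close to the identity, and the finished values are as claimed. We may take

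$$
\mathsf f_j=C_\theta(2^j/\varepsilon)^C\,2^{j^2},\qquad\mathsf a_j=C_\theta(2^j/\varepsilon)^C\,2^{-(1-\theta)j^2}.
$$

The logarithm of $\mathsf f_j\prod_{i<j}\mathsf a_i$ is then at most $C_\theta(|\log\varepsilon|^2+j^2)-(1-\theta)j^3/5$. Summing over $j$ gives the bound. ∎

Let now $z$ be normalised with $D(z)\le d$, where $d$ is small. Consider the parameters

$$
w=e_2,\qquad\lambda=d,\qquad c=\sqrt{1-T},\qquad\kappa=-N(1-d^2)/d,\qquad\varepsilon=d^4 .\tag{11}
$$

Then $|\zeta|\le Cd$. By (8), the state $z+r\zeta$ has $B=(1,rd)$ and $R=T\,B\otimes B+N\mathsf J+r\kappa\,e_2\otimes e_2$. For $r\in\mathcal R$, its quantities $N'$ and $T'$ therefore satisfy

$$
N'=\frac{(1-r^2)N}{|B|^4},\qquad|T'-T|=\frac{|4Nrd+r\kappa(r^2d^2-1)|}{|B|^4}\le\frac{2|N|}{d}\le\frac{d^2}{10}.\tag{12}
$$

In particular, $N'=0$ for $r=\pm1$.

**Proposition 5.2.** *For every $\Lambda$ there are $d_*,C>0$ with the following property. Let $z\in\mathcal K_\Lambda$ with $D(z)\le d\le d_*$, and let $0<d'<d$. Then $z$ has a replacement whose values $z'$ satisfy*

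$$
D(z')\le d',\qquad |z'-z|\le Cd .
$$

*Its tiling satisfies $W_\theta\le\exp(C_\theta|\log d'|^3)$.*

*Proof.* We first reduce the defect to $\frac34d$. Apply Lemma 5.1 with the parameters (11). Since $|1-r^2|\le0.21$ on $\mathcal R$, (12) shows that all resulting states satisfy

$$
|T|\le\tfrac65d^2,\qquad20|N|\le\tfrac14d^3 .
$$

Leave a cube alone if $|T|\le d^2/2$ on it. Otherwise normalise its value and apply Lemma 5.1 again, with

$$
\varepsilon=d^4,\quad w=e_1+\varepsilon e_2,\quad\lambda=|T|^{1/2},\quad c^2=1+\operatorname{sgn}T,\quad\kappa=-2(1-c^2)\lambda .
$$

In (8) the terms linear in $r\lambda$ cancel up to $O(\varepsilon)$. The new states therefore have

$$
T'=\frac{(1-r^2)T}{(1+r\lambda)^2}+O(d^4),\qquad N'=\frac{N}{(1+r\lambda)^2}+O(d^4).
$$

For small $d$, all states now satisfy $|T|\le d^2/2$ and $20|N|\le d^3/3$. Hence their defect is at most $\frac34d$. They have moved by at most $Cd$, and the weight is at most $\exp(C_\theta|\log d|^2)$.

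Repeat this with $\frac34d,\ (\frac34)^2d,\dots$ until $d'$ is reached. This takes at most $C|\log d'|$ rounds. The displacements form a geometric series, so all states stay in $\mathcal K_{2\Lambda}$ if $d_*$ is small. Multiplying the weights gives the claim. ∎

## 6. The algorithm, its convergence and the regularity of the solutions

**Algorithm 6.1.** Let $z\in\mathcal K_\Lambda$ with $D(z)\le d_1$. Set

$$
d_k=2^{1-k}d_1,\qquad L_k=\lceil\exp(k^4)\rceil,\qquad L_k'=\lceil\exp(k^{9/2})\rceil .
$$

Start with the constant field $z$ and declare $Q_0$ active. At stage $k\geq 1$ every active cube carries a state of defect at most $d_k$. In each such cube do the following.

- **(i)** Insert the plates of Proposition 4.2, with $L=L_k$ and the parameters (11) for $d=d_k$.
- **(ii)** In each core cube from (i), insert the plates of Proposition 4.3 with $L=L_k'$. The resulting core cubes are finished and are never modified again.
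- **(iii)** In each layer cube from (i) or (ii), apply Proposition 5.2 with $d'=d_{k+1}$. The resulting cubes are active at stage $k+1$.

**Theorem 4.** *For every $\Lambda$ there is $C>0$ such that the following holds for all sufficiently small $d_1$. Algorithm 6.1 is well defined and converges to a replacement of $z$. The values of this replacement are exact and lie within $Cd_1^{1/3}$ of $z$. For every $\theta\in(0,1)$, its weight $W_\theta$ is bounded in terms of $\theta$, $\Lambda$ and $d_1$.*

*Proof.* By (12), the core states from (i) have $N=0$ and $|T|\le2d_k^2$. So step (ii) is admissible, and it produces exact states on its core.

Steps (i) and (ii) move the state by at most $Cd_k$. The layer states thus have $|T|+|N|\le Cd_k$, that is, defect at most $Cd_k^{1/3}$. Step (iii) is therefore admissible, and it moves them by at most $Cd_k^{1/3}$. The total displacement is at most

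$$
C\sum_kd_k^{1/3}\le Cd_1^{1/3}.
$$

For small $d_1$ it follows inductively that all states remain in $\mathcal K_{2\Lambda}$. The constants are therefore uniform.

Allow $C_\theta$ to depend on $\Lambda$ and $d_1$. By Propositions 4.2, 4.3 and 5.2, the hypotheses of Lemma 3.4 hold with

$$
\mathsf f_k=e^{C_\theta k}(L_kL_k')^\theta,\qquad
\mathsf a_k=e^{C_\theta k^3}\big(L_k^{\theta-1}+L_k^\theta(L_k')^{\theta-1}\big).
$$

We have $\mathsf f_k\le\exp(C_\theta k^{9/2})$ and $\mathsf a_k\le C_\theta\exp(-\frac12(1-\theta)k^4)$. Hence

$$
\mathsf f_k\prod_{i<k}\mathsf a_i\le\exp\Big(C_\theta k^{9/2}-\frac{1-\theta}{10}k^5\Big).
$$

This is summable for every $\theta<1$. ∎

The passage from weights to regularity is the space-time form of the estimate used in [DRTZ].

**Lemma 6.2.** *Let $g\in L^\infty(\mathbb R^3)$ be constant on each cube of a disjoint family $\mathcal Q$, and zero almost everywhere else. If $sp<1$, then*

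$$
[g]_{W^{s,p}(\mathbb R^3)}^p\le C(s,p)\,\|g\|_\infty^p\,W_{sp}(\mathcal Q).
$$

*Proof.* If $g(X)\ne g(X')$, then one of the two points lies in some $Q\in\mathcal Q$ and the other lies outside $Q$. Moreover,

$$
\int_Q\int_{Q^c}\frac{dX'\,dX}{|X-X'|^{3+sp}}\le C\int_Q\operatorname{dist}(X,\partial Q)^{-sp}\,dX\le C\,\ell(Q)^{3-sp}.
$$

Summing over $Q$ gives the claim. ∎

Let $R^\circ$ denote the trace-free part of $R$. On $\mathcal K_\Lambda$ we have $D\le C|R^\circ|^{1/3}$ whenever $|R^\circ|\le1$. Applying Theorem 4 in every cube of a tiling, and then Lemma 6.2, we obtain the following statement.

**Corollary 6.3.** *Let a subsolution be exact outside a bounded open set $U$. Suppose that $U$ has a tiling with $W_\theta<\infty$ for all $\theta<1$, and that on each of its cubes the subsolution is a constant in $\mathcal K_\Lambda$ with $|R^\circ|\le\delta$.*

*If $\delta$ is small in terms of $\Lambda$, there is a solution of (1) which agrees with the subsolution outside $U$. The difference of the two fields of states is bounded by $C\delta^{1/9}$ and belongs to $W^{s,p}(\mathbb R^3)$ whenever $sp<1$.*

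## 7. Proofs of the main results

*Proof of Theorem 1.* Take the exact state $z=(0,e_1,-e_1\otimes e_1)$ and fix $\lambda=\min\{\eta,1\}/4$. Apply Proposition 4.2 with $w=e_2$, $c=1$ and $\kappa=0$. Choose $L$ so large that the core has volume at least $\frac12$.

By (8), all states $z+r\zeta$ are exact. So the replacement has $|R^\circ|\le C\varepsilon$. By Lemma 6.2 it belongs locally to $W^{s,p}$ for $sp<1$. For small $\varepsilon$, Corollary 6.3 gives a solution with properties (1) and (2).

Write $b=B-e_1$. The solution satisfies $|u+b|\le C\varepsilon^{1/9}$ everywhere, and $|b|\ge\lambda/2$ on at least half of $Q_0$. The fields $u$ and $b$ are divergence-free and compactly supported, so their spatial means vanish. Hence

$$
\int_0^1\Big(\mathcal E(t)-\frac12\Big)dt=\frac12\int_{Q_0}|u|^2+|b|^2\ge\frac{\lambda^2}{16},
\qquad
\int_0^1\mathcal H(t)\,dt=\int_{Q_0}u\cdot b\le-\frac{\lambda^2}8+C\varepsilon^{1/9}.
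$$

The last quantity is negative for small $\varepsilon$. Since $\mathcal E=\frac12$ and $\mathcal H=0$ for $t\notin(0,1)$, property (3) follows. ∎

*Proof of Theorem 2.* Let $\varepsilon>0$ be small. Define an even, continuous, piecewise affine function $H$ by

$$
H(\varrho)=\frac\varepsilon4\ \text{ on }[0,\tfrac\varepsilon3],\qquad H'(\varrho)=\frac98\ \text{ on }(\tfrac\varepsilon3,\varepsilon),\qquad H(\varrho)=\varrho\ \text{ on }[\varepsilon,\infty).
$$

Then $\int_0^\varepsilon H=\varepsilon^2/2$, and the mean of $(H')^2$ over $(-\varepsilon,\varepsilon)$ is $27/32$. Let $\Phi$ be the primitive of $H$ with $\Phi(0)=0$. Near the line $x_1=t$ set

$$
\chi=\alpha t^2\,\Phi\Big(\frac{x_1-t}{t}\Big),\qquad B=(1,\partial_1^2\chi),\qquad u=(0,\partial_t\partial_1\chi),\qquad S=-e_1\otimes e_1-\partial_t^2\chi\,\mathsf J .
$$

The function $\chi$ is $C^1$ and piecewise quadratic, so this is a piecewise constant subsolution. Outside the wedge $|x_1-t|<\varepsilon t$ we have $\chi=\frac\alpha2(x_1-t)|x_1-t|$, and the subsolution coincides with (2).

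Inside the wedge put $\varrho=(x_1-t)/t$ and $\mathcal D=\partial_t+\partial_1$. Then

$$
\partial_1^2\chi=\alpha H',\qquad
\partial_1\mathcal D\chi=\alpha(H-\varrho H')=O(\varepsilon),\qquad
\mathcal D^2\chi=\alpha(2\Phi-2\varrho H+\varrho^2H')=O(\varepsilon^2).
$$

Thus $u_2=-B_2+O(\varepsilon)$ and $S_{12}=-B_2+O(\varepsilon)$, so $R=O(\varepsilon)$. At the second discontinuity use the same construction, shifted by $\frac12$ and with the opposite sign.

Tile the two wedges in $(0,1)\times\mathbb T^2$ by Lemma A.1(i), and apply Corollary 6.3. The resulting solution is almost BV and has $B_1\ge\frac12$. It agrees with (2) outside a set whose slice at time $t$ has area $4\varepsilon t$, so it attains the initial datum.

In the wedges, the energy density is $\frac12+\alpha^2(H')^2$ and $u\cdot B=-\alpha^2(H')^2$, up to errors $O(\varepsilon^{1/9})$. Therefore, for almost every $t$,

$$
\mathcal E(t)-\mathcal E(0)=-\Big(\frac58\alpha^2+O(\varepsilon^{1/9})\Big)\varepsilon t,\qquad
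\mathcal H(t)-\mathcal H(0)=\Big(\frac58\alpha^2+O(\varepsilon^{1/9})\Big)\varepsilon t .
$$

The theorem follows with $\sigma=\frac58\alpha^2\varepsilon$. ∎

*Proof of Theorem 3.* On $\mathbb T^2$ consider the stationary solution with $u=0$, $\pi=0$, and $B=e_1$ for $0<x_2<\frac12$, $B=-e_1$ for $\frac12<x_2<1$. Insert into $(0,\frac12)^3$ a rescaled copy of the solution from Theorem 1 with $\eta=\frac12$. The result is almost BV, has $|B|\ge\frac12$, and conserves neither $\mathcal E$ nor $\mathcal H$.

Its magnetic field has mean zero. Hence $B=\nabla^\perp\psi$ for a periodic function $\psi$ of mean zero. By the induction equation, $\partial_t\psi+u\cdot\nabla\psi$ depends only on $t$, and integrating in $x$ shows that it vanishes. So $\psi$ is Lipschitz in space-time and $\int\psi^2\,dx$ is a positive constant.

On $\mathbb T^3$ consider the fields $(u,0)$ and $(B,\psi)$, independent of $x_3$. The third components of (1) read

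$$
\operatorname{div}(\psi\nabla^\perp\psi)=0,\qquad \partial_t\psi+\operatorname{div}(\psi u)=0,
$$

and both equations hold. The cross helicity is unchanged, and the energy changes by the constant $\frac12\int\psi^2$.

A periodic vector potential is $(V_1,V_2,\psi)$, where $\partial_1V_2-\partial_2V_1=\psi$. Integrating by parts, the magnetic helicity equals

$$
\int V\cdot\nabla^\perp\psi+\psi^2\,dx=2\int\psi^2\,dx>0 .\qquad∎
$$

## Appendix A. A covering result

**Lemma A.1.**

*(i) If a unit cube is cut by $J$ planes, the resulting pieces have a tiling with $W_\theta\le C_\theta(J+1)$.*

*(ii) Let $\Psi$ be an affine map of $\mathbb R^3$ whose linear part and its inverse are bounded by $K\ge1$. Let a subsolution equal $z$ outside $\Psi(Q_0)$ and be constant on $\Psi(Q)$ for every $Q$ in a tiling $\mathcal Q$ of $Q_0$. Then $z$ has a replacement with the same values. Each subfamily of $\mathcal Q$ corresponds to a subfamily of the new tiling with the same volume, and with weight larger by a factor of at most $C_\theta K^6$.*

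*Proof.* (i) Take the maximal open dyadic cubes which meet none of the planes. If such a cube has side $2^{-n}$ with $n\geq1$, its parent meets one of the planes. There are thus at most $CJ4^n$ of them. Finally, $\sum_n4^n2^{-n(3-\theta)}<\infty$ because $\theta<1$.

(ii) The image of a unit cube under $\Psi$ or $\Psi^{-1}$ meets at most $CK^3$ cubes of the unit lattice. By (i), it has a tiling of weight at most $C_\theta K^3$.

Tile $\Psi^{-1}(Q_0)$ in this way. The images of its cubes under $\Psi$ are rescaled translates of $\Psi(Q_0)$, and they cover $Q_0$ up to a null set. Insert a rescaled copy of the given subsolution into each of them. Every resulting cell is the image under $\Psi$ of a cube of some side $\ell$. It can therefore be tiled with weight at most $C_\theta K^3\ell^{3-\theta}$. Volume fractions are preserved at each step. ∎
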